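# Veech surfaces in hyperelliptic components

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the primitive Veech surfaces in the hyperelliptic components of strata of abelian differentials, in every genus $g\ge3$ and for every trace field. They are the affine images of Veech's regular and double regular polygons. In particular, beyond genus 2, the regular dodecagon gives the only primitive example with a quadratic trace field. This determines the closed orbits left open in Apisa's description of orbit closures in these components. The proof studies a wave equation for abelian integrals near a critical point of the modular embedding.

## 1. Introduction

Suppose $X$ is a complex hyperelliptic curve of genus $g$, equipped with a differential,
$$X:\ y^2=f(x),\qquad \omega=dx/y,\qquad n=\deg f\in\{2g+1,2g+2\}.$$
Such pairs form the hyperelliptic components $\mathcal H^{\rm hyp}(2g-2)$ and $\mathcal H^{\rm hyp}(g-1,g-1)$, on which $\mathrm{GL}_2^+(\mathbb R)$ acts. A pair is a *Veech surface* if its stabiliser is a lattice in $\mathrm{SL}_2(\mathbb R)$. Its orbit then projects to a Teichmüller curve. It is *primitive* if $\omega$ is not pulled back from a curve of smaller genus.

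By work of Apisa [A1, A2] and Eskin–Filip–Wright [EFW], every proper orbit closure in these components for $g\ge3$ comes from branched covers, apart from finitely many primitive Teichmüller curves in each genus. The problem of finding these curves was left open (see [A2, §1]), and we solve it here.

### 1.1. Classification

**Theorem 1.1** (Main classification). *Let $g\ge3$. Up to the action of $\mathrm{GL}_2^+(\mathbb R)$, there are exactly three primitive Veech surfaces in the hyperelliptic components of genus $g$:*

| $f(x)$ | flat model | component |
|---|---|---|
| $x^{2g+1}-1$ | double regular $(2g+1)$-gon | $\mathcal H^{\rm hyp}(2g-2)$ |
| $x(x^{2g}-1)$ | regular $4g$-gon | $\mathcal H^{\rm hyp}(2g-2)$ |
| $x(x^{2g+1}-1)$ | regular $(4g+2)$-gon | $\mathcal H^{\rm hyp}(g-1,g-1)$ |

*Every non-arithmetic Veech surface in a hyperelliptic component covers either a Veech surface of genus 2 or an affine image of one of these polygon surfaces.*

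The three families are due to Veech [V1, V2]. The primitive examples in genus 2 are known by work of Calta and McMullen; see [Mc].

Constraints from real multiplication are weakest when the trace field is quadratic, since $\omega$ then has only one Galois conjugate. In that case the answer is as follows.

**Theorem 1.2** (Quadratic trace fields). *A Veech surface with quadratic trace field, in a hyperelliptic component of any genus, covers a surface of genus 2 or an affine image of the regular dodecagon.*

**Corollary 1.3** (Orbit closures). *A primitive translation surface in a hyperelliptic component of genus $g\ge3$ has dense orbit in that component, unless it is an affine image of a surface in the table.*

### 1.2. Method

We use a single Galois conjugate eigenform $P\omega$, where $P$ is a polynomial in $x$. The Harder–Narasimhan filtration forces the associated abelian integrals to satisfy a linear wave equation on the universal curve. It also forces the period $\varphi$ of $P\omega$ to have a critical point. Near the fibre over that point, the wave equation makes $P$ look like one and the same Chebyshev polynomial at each of its zeros. We then show that, on a primitive surface, $P$ has only one zero on this fibre, and that the fibre is a polygon surface.

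**Related work.** Earlier classifications in genus $g\ge3$ assume *algebraic* primitivity, that is, a trace field of degree $g$. Under this assumption, Möller [M3] proved finiteness in $\mathcal H^{\rm hyp}(g-1,g-1)$ and Winsor [W] settled $\mathcal H^{\rm hyp}(2,2)$. Recently Lee settled $\mathcal H^{\rm hyp}(g-1,g-1)$ for $g\ge3$ [L1] and $\mathcal H^{\rm hyp}(2g-2)$ for $g\ge5$ [L2], by an analysis of the cusps. We do not use these results.

Our Hodge-theoretic input comes from Möller [M1, M2] and Yu–Zuo [YZ]. The idea of comparing the Harder–Narasimhan filtration with the eigenforms is due to Bainbridge–Habegger–Möller [BHM]. Applying Picard–Fuchs operators to incomplete integrals is Manin's method [Ma]. Proposition 3.1 and §6.1 adapt two classical facts about orthogonal polynomials: functions of the second kind satisfy the same differential equation as the polynomials, and moments determine a Pearson equation.

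### 1.3. Layout

§2 recalls the Hodge theory and introduces the integrals. §3 derives the wave equation, and §4 studies it at a critical point of $\varphi$. §5 uses primitivity to put $P$ in a normal form. §6 identifies the polygons and proves the results above.

### 1.4. Notation

| | |
|---|---|
| $X_t$, $\iota$ | fibre over $t$, and its hyperelliptic involution |
| $P\omega$, $\varphi$ | conjugate eigenform and its period (§2.1) |
| $k$, $l$ | $\deg P$ and $n-2-2k$ |
| $h$, $\psi$, $e$ | $\varphi'$, $h'/h$, and the order of a fixed zero of $h$ |
| $z$, $F$, $r$ | abelian integrals (§2.2) |
| $\xi$, $U$, $\Sigma$ | $P/\sqrt h$, $dz/d\xi$, and the squared wave speed (§3.2) |
| $C_e$ | Chebyshev polynomial, $C_e(2\cos\theta)=\sin((e+1)\theta)/\sin\theta$ |

## 2. Background on Teichmüller curves

Until §6.3, $(X,\omega)$ is a primitive Veech surface of genus $g\ge3$ in a hyperelliptic component, so $n\ge7$. Its trace field is not $\mathbb Q$, as otherwise it would cover a torus [GJ].

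### 2.1. The Hodge bundle

The orbit of $(X,\omega)$ gives a holomorphic family $X_t:y^2=f(x,t)$ over a half-plane. The absolute and relative periods of $\omega=dx/y$ have the form $a+bt$. The cup product of $[\omega]$ and $\partial_t[\omega]$ is non-zero, since up to sign it is the area of $X$.

The family descends to a finite cover $B$ of the Teichmüller curve, with unipotent monodromy at the cusps. We extend Hodge bundles over the cusps in the usual way.

**Theorem 2.1** (Möller, Yu–Zuo).

1. *The local system $V_0$ spanned by $[\omega]$ and $\partial_t[\omega]$, and each of its Galois conjugates, is an orthogonal direct summand of the variation of Hodge structure $H^1(X_t)$. The logarithmic Kodaira–Spencer map of $V_0$ is an isomorphism* [M1].
2. *The difference of two zeros of $\omega$ is a torsion section of the factor of the Jacobian defined by these conjugates* [M2, §3].
3. *The subbundles $E_j=\langle\omega,x\omega,\dots,x^j\omega\rangle$, $0\le j\le g-1$, form the Harder–Narasimhan filtration of the Hodge bundle, and $\deg E_j/E_{j-1}=(1-\frac{2j}{n-2})\deg E_0$* [YZ, §5].

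Fix a Galois conjugate $V\ne V_0$. Its monodromy is conjugate to that of $V_0$ under a field automorphism. So it is non-trivial at every cusp, and is absolutely irreducible on every subgroup of finite index.

**Lemma 2.2.** *There is an integer $1\le k\le g-1$ such that, on every smooth fibre, $V^{1,0}$ is spanned by $P\omega$ with $P$ a polynomial of degree exactly $k$, and $V$ is orthogonal to $x^j\omega$ for $j<k$. The Kodaira–Spencer map of $V$ is non-zero and has a zero on $B$.*

*Proof.* The Hodge bundle is $V^{1,0}\oplus(V^\perp)^{1,0}$, and Harder–Narasimhan filtrations are compatible with direct sums. So for some $k\ge1$ we have $E_{k-1}\subset V^\perp$ and $E_k=E_{k-1}\oplus V^{1,0}$.

As $\deg V^{1,0}<\deg E_0$, the Kodaira–Spencer map of $V$ is not an isomorphism. It is one at each cusp, where its residue is given by the non-trivial unipotent monodromy. ∎

Choose a flat basis $\mathbf a,\mathbf b$ of $V$, and scale $P$ so that $[P\omega]=\mathbf a+\varphi(t)\mathbf b$. Then $h=\varphi'$ represents the Kodaira–Spencer map. After translating $t$ and rescaling $\mathbf b$, we may assume that
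$$h=t^e+O(t^{e+1}),\qquad e\ge1.$$
Put $\psi=h'/h$ and $l=n-2-2k\ge1$.

### 2.2. Abelian integrals

There is a unique polynomial $Q$ of degree $\le n-2$ such that $Q\omega$ has no residues and has class $\mathbf b$. Integrating along the fibres from a finite Weierstrass section, put
$$z=\int\omega,\qquad F=\int P\omega,\qquad r=\int Q\omega.$$

**Definition 2.3** (Branches). A *branch* is a local determination of $(z,F,r)$, possibly modified to
$$(z+a+bt,\ F+a'+b'\varphi,\ r+b'),\qquad a,b,a',b'\in\mathbb C.$$
We write $\mathcal A=\langle1,\ r,\ F-\varphi r\rangle$.

Continuation along a fibre replaces one branch by another, and so does $-\iota^*$. The space $\mathcal A$ consists of integrals whose classes are flat sections of $V$. It is independent of the branch, it is preserved by monodromy over $B$, and $\mathcal A/\mathbb C\cong V$.

**Lemma 2.4.** *Near a point at infinity, there is a branch for which $z$, $F$, $r$ are respectively $x^{1-n/2}$, $x^{-l/2}$, $x^{l/2}$ times power series in $1/x$. Their coefficients are holomorphic in $t$, and their constant terms vanish nowhere.*

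*Proof.* If $n$ is odd, take the branch that is odd under $\iota$. If $n$ is even, the values of $z$ and $F$ at the point are half of their integrals between the two zeros of $\omega$. By Theorem 2.1(2) these have the form $a+bt$ and $a'+b'\varphi$, and we subtract them. This gives the claim for $z$ and $F$.

Now $r/y$ is a power series in $1/x$ without constant term. For $j\le g-1$, the reciprocity law identifies its coefficient of $x^{-j-1}$ with a non-zero multiple of the cup product of $\mathbf b$ and $[x^j\omega]$. This is zero for $j<k$ and non-zero for $j=k$. ∎

We always use this branch at infinity. At all finite points, $(z,t)$ are local coordinates on the family. *Unless stated otherwise, subscripts denote partial derivatives in these coordinates.* Thus $F_z=P$. The operators $\partial_t$ and $z\partial_z$ do not increase orders of growth at infinity.

## 3. The wave equation

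In this section we show that all elements of $\mathcal A$ satisfy one second order equation. Put
$$M=F_t-hr,\qquad S=F_{tt}-\psi F_t=M_t+hr_t-\psi M,$$
$$Y=(2P_t-\psi P)\partial_t-S\partial_z,\qquad \mathcal L\Theta=\Theta_{tt}-\partial_z\Bigl(\frac{Y\Theta}{P_z}\Bigr).$$
A change of branch replaces $\partial_t$ by $\partial_t+b\partial_z$ for a constant $b$, and has the effect
$$M\mapsto M+bP,\qquad S\mapsto S+b(2P_t-\psi P)+b^2P_z,\qquad Y\mapsto Y+P_z(2b\partial_t+b^2\partial_z).\tag{3.1}$$
Hence $\mathcal L$ is independent of the branch. It commutes with $\iota$ and kills constants.

**Proposition 3.1.** *Let $\Theta\in\mathcal A$. On every fibre with $h\ne0$, the function $Y\Theta/P_z$ is holomorphic at all finite points, and $\mathcal L\Theta=0$.*

*Proof.* The periods of $\Theta$ are constant, and so is $\Theta+\iota^*\Theta$. Therefore $(\mathcal L\Theta)\,dz$ is single-valued and $\iota$-invariant, so it is a rational differential on the $x$-line. Near a finite point it has a primitive of the form
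$$(\text{holomorphic})-Y\Theta/P_z.$$
It thus has no residues, and equals $d\Psi$ with $\Psi\in\mathbb C(x)$. Moreover $\Psi P_z=\Psi\,y\,dP/dx$ is holomorphic at finite points, which forces $\Psi\,dP/dx$ to be a polynomial.

At infinity $\mathcal L\Theta=O(x^{l/2})$, so $d\Psi=O(x^{-k-1})\,dx$. We may then take $\Psi=O(x^{-k})$. The polynomial $\Psi\,dP/dx$ is $O(1/x)$, so $\Psi=0$. Both claims follow. ∎

### 3.1. First integrals

Let $W_2=Yr/P_z$ and $W_1=Y(F-\varphi r)/P_z+\varphi W_2$. By Proposition 3.1, they are holomorphic for $h\ne0$, and
$$\begin{aligned}
P_zW_1&=(2P_t-\psi P)M-SP=2P_tM-P(M_t+hr_t), &\partial_zW_1&=M_t-hr_t,\\
P_zW_2&=(2P_t-\psi P)r_t-Sr_z, &\partial_zW_2&=r_{tt}.
\end{aligned}\tag{3.2}$$
The second formula for $P_zW_1$ shows that $W_1$ extends holomorphically across $h=0$.

Let $H$ be the polynomial part of $r^2$ at infinity. It has degree $l$ in $x$, and its coefficients are holomorphic in $t$.

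**Lemma 3.2.** *Let $\eta=(M^2-PW_1)/h$. There are meromorphic functions $\eta_0(t)$ and $\sigma(t)$, independent of the branch, such that*
$$\eta_z=2(Pr_t-Mr_z),\qquad \eta=hH+\eta_0,\tag{3.3}$$
$$\tfrac12(\eta_t-\psi\eta)+Mr_t-PW_2=\sigma.\tag{3.4}$$

*Proof.* By (3.1), $\eta$ is independent of the branch. It is also $\iota$-invariant, so it is a polynomial in $x$. Using (3.2) and $M_z=P_t-hr_z$, we find
$$h\eta_z=-2hMr_z+P(\psi M+S-M_t+hr_t)=2h(Pr_t-Mr_z).$$
So along a fibre
$$d\eta=h\,d(r^2)+2(Pr_t-F_tr_z)\,dz.$$
The last term is $O(dx/x)$, and (3.3) follows.

The $z$-derivative of the left side of (3.4) reduces to $r_z(S-M_t-hr_t+\psi M)=0$. Its independence of the branch follows from (3.1) and (3.3). ∎

Eliminating between the two rows of (3.2), we obtain for $h\neq0$ that
$$P_z\ \text{ divides both }\ (2P_t-\psi P)H_z\ \text{ and }\ SH_z.\tag{3.5}$$

### 3.2. The Legendre transform

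For $h\ne0$, put
$$\xi=\frac P{\sqrt h},\qquad U=\frac1{\xi_z},\qquad \Sigma=\xi_t^2-\frac{\xi_zS}{\sqrt h},\qquad\chi=\frac{\psi'}2-\frac{\psi^2}4 .$$
Note that $2P_t-\psi P=2\sqrt h\,\xi_t$. By (3.1), $\Sigma$ is independent of the branch. It is $\iota$-invariant and $O(P^2)$ at infinity, so it is a polynomial in $x$ of degree $\le2k$.

**Lemma 3.3.**

1. *Along a curve of simple zeros of $P$, the ratio $\rho=M/P_z$ is constant, and $\rho\Sigma=-\sigma$.*
2. *Along a curve on which $\xi_z=0$ and $\xi$ is a non-zero constant, $\Sigma$ vanishes to order at least 2.*

*Proof.* (1) Differentiate the formula for $W_1$ in $z$ and compare with $\partial_zW_1=M_t-hr_t$. At $P=0$ this gives $M_t=(MP_t/P_z)_z$, that is, $\rho_tP_z=\rho_zP_t$. So $\rho$ is constant along the curve. At $P=0$, equation (3.4) reads
$$h\sigma=M(S-P_t^2/P_z)=-h\rho\Sigma.$$

(2) On the curve $\xi_t=0$, so $SP=0$ by (3.2). Thus $\xi_t$, $\xi_z$ and $S$ all vanish there. ∎

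**Proposition 3.4.** *In the coordinates $(\xi,t)$, the operator*
$$\mathcal D=\partial_t^2-\partial_\xi^2\circ\Sigma-\chi\,\partial_\xi\circ\xi$$
*kills $U\Theta$ for every $\Theta\in\mathcal A$.*

*Proof.* Let $\tilde F=F/\sqrt h$, so that $\xi=\tilde F_z$ and $S/\sqrt h=\tilde F_{tt}+\chi\tilde F$. View $w=\xi z-\tilde F$ as a function of $(\xi,t)$. Then $w_\xi=z$, $w_{\xi\xi}=U$ and
$$w_{tt}=\Sigma U+\chi(\xi w_\xi-w).\tag{3.6}$$
Put $v_0=w_{\xi t}=-\xi_t/\xi_z$. For any function $\Theta$ we have $U^{-1}\partial_t|_\xi(U\Theta)=\Theta_t+(v_0\Theta)_z$. Applying this twice gives
$$U^{-1}\mathcal D(U\Theta)=\Theta_{tt}+\partial_z\Bigl(2v_0\Theta_t+(v_0^2-\Sigma U^2)\Theta_z+\bigl[w_{\xi tt}-(\Sigma U)_\xi-\chi\xi U\bigr]\Theta\Bigr).$$
The square bracket vanishes by (3.6), and $v_0^2-\Sigma U^2=S/P_z$. So the right side is $\mathcal L\Theta$. ∎

### 3.3. Expansions at infinity

Let $\Lambda=\sqrt h\,Ur$. Each of $U,r,F,\Lambda,\Sigma$ has an expansion $\xi^\alpha\sum_{j\ge0}a_j(t)\xi^{-j/k}$, with
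$$\alpha=-1-\tfrac{n-2}{2k},\quad \tfrac l{2k},\quad -\tfrac l{2k},\quad -2,\quad 2$$
respectively. In the first four cases $a_0\ne0$. We call $j$ the *depth* of a term. Since $\mathcal D$ kills $Ur$ and $U(F-\varphi r)$,
$$2\sqrt h\ \partial_t|_\xi\Lambda=\mathcal D(UF).\tag{3.7}$$

**Lemma 3.5.** *Suppose $2k\nmid ej$.*

1. *If the coefficient of $\Lambda$ of depth $j$ is constant, then it is zero.*
2. *If $j<l$, then the coefficient of $\Sigma$ of depth $j$ is zero.*

*Proof.* (1) We have $\Lambda=h\,r\,dz/dP$, and $r\,dz/dP=\sum b_j(t)P^{-2-j/k}$ with $b_j$ holomorphic at $t=0$. The coefficient in question is $b_jh^{-j/2k}$. If it is a non-zero constant, then $ej/2k$ is an integer.

(2) By (3.7), the coefficients of $\Lambda$ of depth $<l$ are constant. The equation $\mathcal D(\Lambda/\sqrt h)=0$ then gives
$$(\Sigma\Lambda)_{\xi\xi}=-\chi(\xi\Lambda)_\xi-\chi\Lambda$$
up to terms of depth $\ge l$. By (1), every depth $i<l$ that occurs in $\Lambda$ or in $\Sigma\Lambda$ satisfies $2k\mid ei$. The same then holds for their quotient. ∎

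## 4. The special fibre

In this section we study the fibre $X_0$, where $h$ vanishes to order $e$. Put
$$v=-\frac MP,\qquad\delta=\partial_t+v\partial_z,\qquad \tau=\frac{\delta P}P,\qquad T=\frac{r_z}P,\qquad\kappa=\frac{H_z}{P_z}.$$
Where $P\ne0$ we may use $(F,t)$ as coordinates. Then $\delta=\partial_t|_F+hr\,\partial_F$ and $T=\partial_Fr$. By (3.3) we have $\delta r=hH_z/2P$. Hence $\partial_t|_F\,r$ and $\partial_t|_F\,T$ are $O(t^e)$.

Substitute $r_t=\delta r+TM$ and $W_2=TW_1+(2P_t-\psi P)\,\delta r/P_z$ into (3.4), and divide by $h/2$. This shows that
$$\delta H+2\eta T+(\psi-2\tau)P\kappa\quad\text{depends only on }t.\tag{4.1}$$

**Lemma 4.1.**

1. *We have $\eta_0=c/t+O(1)$ with $c\ne0$, and $2cT+eP\kappa$ is constant on $X_0$.*
2. *On $X_0$, $\tau=-v_z$ is a rational function of $x$ with poles only at zeros of $P$. It can be written as $\tau_\infty+\tau_1$, with $\tau_\infty$ constant and $\tau_1=O(x^{-2k/e})+O(x^{-l})$.*

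*Proof.* (1) By (4.1), $2\eta_0T_z+\psi(P\kappa)_z$ is holomorphic at a general point of $X_0$. Both $T$ and $P\kappa$ grow like $x^l$, so neither is constant on $X_0$. As $\psi=e/t+O(1)$, the claim follows.

(2) On $X_0$ we have $M_z=P_t$, so $\tau=-v_z$. This is $\iota$-invariant and independent of the branch. From the definitions,
$$\Sigma/\xi^2=\psi^2/4-\psi\tau+\bigl(P_t^2-P_z(M_t+hr_t)\bigr)/P^2 .$$
Expand in powers of $P^{-1/k}$, take residues at $t=0$, and apply Lemma 3.5(2). ∎

### 4.1. Zeros of the conjugate form

At a zero of $P$ on $X_0$, we use a branch with $z=F=r=0$ at that point. At a Weierstrass point we take the odd branch.

**Proposition 4.2.** *Suppose $e\ge2$. At every zero of $P$ on $X_0$ there are constants $p,\nu$ such that, on $X_0$,*
$$P=pz^e(1+O(z^e)),\qquad v=\nu/z+O(1),\qquad \nu^{e+1}p^2=c.$$

*Proof.* By (3.2), modulo $h$ we have
$$h\eta P_z+h'rP^2\equiv F_t^2P_z-2PP_tF_t+P^2F_{tt}=-P^3\,(\partial_t|_F)^2z .$$
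On a small annulus around the zero, and for small $t$, define $\zeta$ close to $z$ by $F(z,t)=F(\zeta,0)$. The congruence and Lemma 4.1(1) give
$$z=\zeta+tv(\zeta)+t^{e+1}v_1(\zeta)+O(t^{e+2}),\qquad e(e+1)\,v_1P\,d\zeta=c\,d(1/P)-e\,r\,d\zeta,\tag{4.2}$$
where $v,P,r$ are restricted to $X_0$.

Since $F$ is holomorphic in $z$ inside the annulus, $\oint z^{a+1}dF=0$ for all $a\ge0$. The coefficient of $t^e$ shows that $v^eP$ is holomorphic. The coefficient of $t^{e+1}$ gives
$$\binom{a+1}{e+1}\operatorname{Res}\bigl(\zeta^{a-e}v^{e+1}P\bigr)=\frac{c\,a(a+1)}{e(e+1)}\operatorname{Res}\bigl(\zeta^{a-1}/P\bigr).\tag{4.3}$$

Let $\mu$ be the order of the zero of $P$, and $s$ the order of the pole of $v$. Then $es\le\mu$. The right side of (4.3) is non-zero for $a=\mu$ and zero for $a>\mu$. So $\mu\ge e$, and $v^{e+1}P$ has a pole of order exactly $\mu-e+1$. In other words,
$$(e+1)s=2\mu-e+1 .$$
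Now $\mu\ge e$ gives $s\ge1$, and $\mu\ge es$ gives $(e-1)(s-1)\le0$. Hence $s=1$ and $\mu=e$.

For $1\le a<e$, equation (4.3) says that the polar part of $1/P$ is a single term. For $a=e$ it says that $\nu^{e+1}p=c/p$. ∎

In particular, for $e\ge2$ there is a polynomial $R_0(x)$ with $R_0^e=P^2$ on $X_0$. Its zeros are simple at roots of $f$ and double elsewhere. The former can occur only when $e$ is even.

**Proposition 4.3.** *Suppose $e\ge2$. Then $\Pi=\tau_1R_0$ is a non-zero constant, and $\nu$ is the same at all zeros of $P$. Near each of them, $R_0\sim\Pi z^2/\nu$.*

*Proof.* Near a zero, $R_0=p_1z^2(1+O(z^2))$ with $p_1^e=p^2$, and $\tau_1=\nu/z^2+O(1)$. So $\Pi$ is a polynomial in $x$, and $\Pi=\nu p_1+O(z^2)$.

Say $R_0$ has $m_1$ simple and $m_2$ double zeros. Then $d\Pi/dx$ vanishes at the $m_2$ double zeros. On the other hand, $dP/dx$ has $m_1+m_2-1$ zeros, counted with multiplicity, at which $P\ne0$. By Lemma 4.1(1), $\kappa$ has no poles there, so they are zeros of $dH/dx$. Thus $l\ge m_1+m_2$. By Lemma 4.1(2),
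$$\deg\Pi\le\max(0,\ m_1+2m_2-l)\le m_2 .$$
So $\Pi$ is constant and equals $\nu p_1\neq0$. Finally, $\nu=c/\Pi^e$ by Proposition 4.2. ∎

### 4.2. The local model

Consider a point of $X_0$ at which $P\sim pz^e$ and $v\sim\nu/z$, with $p\nu\ne0$. Here we allow $e=1$. Give $z$ weight 1 and $t$ weight 2, and write
$$z=\zeta_1+\zeta_2,\qquad \nu t=\zeta_1\zeta_2,\qquad Z=z/\sqrt{\nu t}.$$

**Lemma 4.4.** *The parts of lowest weight of $F$, $Y/P_z$ and $\mathcal L$ are*
$$\bar F=\frac{p\,(\zeta_1^{e+1}+\zeta_2^{e+1})}{e+1},\qquad -\frac{z\partial_t+\nu\partial_z}t,\qquad \frac\nu t\,\partial_{\zeta_1}\partial_{\zeta_2}.$$
*As $t\to0$ with $Z$ bounded, $\xi\to p\nu^{e/2}C_e(Z)$. Where $C_e'(Z)\ne0$, also $M/P_z\to-\nu C_{e-1}(Z)/C_e'(Z)$.*

*Proof.* Modulo $t^{e+1}$ we have $F=F(\zeta,0)$ with $z=\zeta+tv(\zeta)$. This is (4.2) for $e\ge2$, and is immediate for $e=1$. Solve for $\zeta$ as a power series in $t$ over $\mathbb C((z))$. Its part of lowest weight is the root $\zeta_1=z-\nu t/z-\cdots$ of $\zeta+\nu t/\zeta=z$. Now $\zeta_2^{e+1}\equiv0 \bmod t^{e+1}$, and holomorphic multiples of $t^{e+1}$ have weight greater than $e+1$. This gives $\bar F$.

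We have
$$\nu\,\partial_{\zeta_1}\partial_{\zeta_2}=t\partial_t^2+z\partial_z\partial_t+\partial_t+\nu\partial_z^2,$$
and this operator kills $\bar F$. Together with Euler's identity, this yields
$$2t\bar F_{zt}-e\bar F_z=-z\bar F_{zz},\qquad t\bar F_{tt}-e\bar F_t=\nu\bar F_{zz}.$$
The formulas for $Y/P_z$ and $\mathcal L$ follow. The two limits are obtained by differentiating $\bar F$. ∎

## 5. Normal form of the conjugate eigenform

In this section we bring in primitivity, and prove the following result.

**Theorem 5.1** (Normal form). *On $X_0$, the polynomial $P$ has a single zero in the $x$-line, and Lemma 4.4 applies there. For small $t\ne0$ there is an affine change of $x$, holomorphic in $\sqrt t$, after which one of the following holds for a constant $\gamma\neq0$:*

- **(I)** *the zero is not a Weierstrass point, $x\to Z$ as $t\to0$, and $\xi=\gamma C_e(x)$;*
- **(II)** *the zero is a Weierstrass point, $e$ is even, $x\to Z^2$ as $t\to0$, and $\xi=\gamma C_e(\sqrt x)$.*

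*Proof.* Propositions 5.4 and 5.5 below give a decomposition $\xi=G(R)$, where $G$ is a polynomial independent of $t$, $R$ is a polynomial in $x$, and $\Sigma$ is a polynomial in $R$. (For $e=1$, take $R$ to be a constant multiple of $\xi$.)

Suppose $R$ has a critical point with non-constant critical value. By Proposition 5.3, $U^2$ is locally a function of $\xi$ there. By Lemma 5.2, so is $x$. This is impossible at a critical point of $\xi$.

So all critical values of $R$ are constant. By Propositions 5.4 and 5.5, all critical points of $R$ are then simple and lie over $0$. Hence $R$ is linear or the square of a linear polynomial, and the latter requires $e$ to be even. Take this linear polynomial as the new $x$. We obtain (II) if $e$ is even and $R$ is linear, and (I) otherwise. ∎

### 5.1. Detecting covers

**Lemma 5.2.** *On every fibre with $h\ne0$, we have $\mathbb C(\xi,U^2)=\mathbb C(x)$.*

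*Proof.* The subfield $\mathbb C(\xi,U)$ of $\mathbb C(X_t)$ defines a quotient curve from which $\omega=U\,d\xi$ is pulled back. By primitivity, it is all of $\mathbb C(X_t)$. Now take $\iota$-invariants, noting that $\iota^*U=-U$. ∎

**Proposition 5.3.** *Let $\Gamma$ be an irreducible curve of finite critical points of $\xi$, on which $\xi$ takes a non-constant value $\xi_0(t)$. Suppose $\Sigma$ is a holomorphic function of $(\xi,t)$ near some point of $\Gamma$. Then $U^2$ is a meromorphic function of $(\xi,t)$ near a general point of $\Gamma$.*

*Proof.* For $\Theta\in\mathcal A$, expand $U\Theta$ as a Puiseux series $\sum_{\alpha>-1}a_\alpha(t)(\xi-\xi_0)^\alpha$. Let $\alpha(\Theta)$ be the least non-integral exponent that occurs, or $\infty$ if there is none.

Suppose $\alpha=\alpha(\Theta)$ is finite. In the equation $\mathcal D(U\Theta)=0$, the terms with exponents $\alpha-2$ and $\alpha-1$ give
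$$\xi_0'^{\,2}=\Sigma(\xi_0),\qquad 2\xi_0'a_\alpha'+\bigl(\xi_0''+(\alpha+1)\Sigma_\xi(\xi_0)+\chi\xi_0\bigr)a_\alpha=0 .$$
As $\xi_0'\ne0$, this determines $a_\alpha$ up to a constant factor. Hence $\alpha(\cdot)$ defines a filtration of $\mathcal A$ whose graded pieces at finite $\alpha$ have dimension at most 1.

The curve $\Gamma$ is algebraic over $B$. Continuation around a loop in $\Gamma$, avoiding finitely many points, multiplies $\xi$ and $U$ by functions of $t$. It therefore preserves the filtration. Such loops give a subgroup of finite index in $\pi_1(B)$, which acts irreducibly on $\mathcal A/\mathbb C\cong V$. So the subspace $\{\alpha(\Theta)=\infty\}$ surjects onto $\mathcal A/\mathbb C$.

Thus, for a suitable branch, $Ur$ and $U(F-\varphi r)$ are holomorphic in $\xi$. So is $UF$, and hence so is $F^2$, because $\partial_\xi(F^2)=2\sqrt h\,\xi\,UF$. Finally, $U^2=(UF)^2/F^2$. ∎

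### 5.2. Simple zero of $h$

**Proposition 5.4.** *Suppose $e=1$. Then $\Sigma$ is a polynomial in $\xi$. All zeros of $P$ on $X_0$ are simple, and $v$ has a pole at each. In particular, they are not Weierstrass points, and all critical values of $\xi$ tend to $\infty$ as $t\to0$.*

*Proof.* By Lemma 4.1(1),
$$M^2-PW_1=c\qquad\text{on }X_0,\tag{5.1}$$
so $M$ and $P$ have no common zero there. At $t=0$, the functions $t(2P_t-\psi P)$ and $tS$ become $-P$ and $-M$. So (3.5) shows that $\kappa$ is a polynomial in $x$ for small $t\neq0$, and by continuity also for $t=0$. Its degree is $l-k$, so $l\ge k$. There are three cases, and we show that only the first occurs.

*Case $l\ge2k$.* By Lemma 3.5(2), $\Sigma$ differs from a multiple of $\xi^2$ by a bounded polynomial, so it is a polynomial in $\xi$. On $X_0$, the polynomial
$$\tau_1P^2=PP_t-P_zM-\tau_\infty P^2\tag{5.2}$$
is bounded by Lemma 4.1(2), and hence constant. At a zero of $P$ of order $\mu$, it vanishes to order exactly $\mu-1$. So $\mu=1$, as required.

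*Case $k<l<2k$.* Expand (4.1) in powers of $t$ at fixed $F$. By Lemma 4.1(1) and $\partial_t|_FT=O(t)$, the coefficient of $t^0$ gives
$$\delta H+\delta(P\kappa)-2\tau P\kappa\in\langle1,P\kappa\rangle\qquad\text{on }X_0.\tag{5.3}$$
For the rest of this case we work on $X_0$, where $\tau_1=O(x^{-l})$.

The function $\delta H-\tau P\kappa=\delta H-\kappa\,\delta P$ is unchanged if $\delta$ is replaced by $\partial_t|_x$, so it is a polynomial. Hence so is $\delta H-\tau_1P\kappa$. The latter is bounded, because $\delta H=\delta(H-r^2)$. Therefore
$$\delta H=\tau_1P\kappa+\text{const},\qquad \delta\kappa=\frac{d(\delta H)-\kappa\,d(\tau P)}{dP}=\tau_1P\frac{d\kappa}{dP}-\tau_\infty\kappa .$$
Substituting into (5.3) gives $\tau_1P^2\,d\kappa/dP\in\langle1,P\kappa\rangle$. This function is bounded at infinity, so it is a constant $c_1$. We have $c_1\ne0$, since $\kappa$ is not constant and $\tau_1$ has poles.

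At a zero of $P$ of order $\mu$, equation (5.1) shows that $M$ is constant modulo $z^\mu$. So $P_t=M_z=O(z^{\mu-1})$, and (5.2) gives $\tau_1P^2=-P_zM(1+O(z^\mu))$. Modulo holomorphic differentials,
$$\frac{d\kappa}P=\frac{c_1\,dP}{\tau_1P^3}\equiv-\frac{c_1\,dz}{MP}\equiv\frac{c_1}c\,v\,dz .$$
Since $\deg\kappa<k$, the differential $d\kappa/P$ is holomorphic at infinity. So the residues of $v\,dz$ add up to zero.

However, $v=\partial_t|_F\,z$ is an integral of the second kind, holomorphic at infinity, with $[dv]=\partial_t[\omega]$. By reciprocity, the sum of these residues is a non-zero multiple of the cup product of $\partial_t[\omega]$ and $[\omega]$. This is a contradiction.

*Case $l=k$.* Here $\kappa$ depends only on $t$, so $\eta$ is linear in $\xi$. The expansions of $U,r,F$ begin with $\xi^{-5/2},\xi^{1/2},\xi^{-1/2}$. Call a term *fractional* if its depth is not divisible by $k$.

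Suppose $U$ or $r$ has a fractional term, and let $j$ be the least depth of one. Then $z$, $F$ and $w$ have no fractional terms of depth $<j$, and by (3.6) neither does $\Sigma$. The right side of (3.7) begins at $\xi^{-3}$, so the fractional terms of $\Lambda$ of depth $\le j$ have constant coefficients. They vanish by Lemma 3.5(1).

In the coordinates $(\xi,t)$, equation (3.3) reads
$$\eta_\xi=h\,(r^2)_\xi+2(F_\xi r_t-F_tr_\xi).$$
The last term begins at $\xi^{-1}$, so $r^2$ has no fractional terms of depth $\le j$. Then neither does $r$, nor $U=\Lambda/(\sqrt h\,r)$. This contradicts the choice of $j$.

So $U^{-2}=\xi_z^2$ is a Laurent series in $1/\xi$. It is also a polynomial in $x$, and hence a polynomial in $\xi$. Lemma 5.2 now gives $k=1$ and $n=5$, contrary to $n\ge7$. ∎

### 5.3. Multiple zero of $h$

We need a theorem of Cyr [C]: *if $\theta\in(0,\pi)\setminus\{\pi/2\}$ is a rational multiple of $\pi$, then $m\tan\theta\ne\tan m\theta$ for all integers $m\ge2$.* It implies that no non-zero critical point of $C_e$ has the form $2\cos\theta$ with $\theta\in\pi\mathbb Q$. Recall also that the roots and critical points of $C_e$ are simple and lie in $(-2,2)$.

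**Proposition 5.5.** *Suppose $e\ge2$. There is a constant $\gamma\ne0$ and, for small $t\ne0$, a polynomial $R$ in $x$ with the following properties.*

1. *$\xi=G(R)$, where $G=\gamma C_e$ if $e$ is odd, and $G(Z^2)=\gamma C_e(Z)$ if $e$ is even.*
2. *At each zero of $P$ on $X_0$, and for a suitable sign of $Z$, $R$ tends to $Z$ if $e$ is odd and to $Z^2$ if $e$ is even.*
3. *A critical point of $R$ with constant critical value is simple, lies over $0$, and occurs only for even $e$.*
4. *$\Sigma$ is a polynomial in $R$.*

*Proof. Step 1: constant critical values.* Fix a zero of $P$ on $X_0$ and a critical point $Z_0=2\cos\theta\ne0$ of $C_e$. By Lemma 4.4, $\xi$ has a curve of simple critical points with $Z\to Z_0$. We claim that $\xi$ is constant along it.

If not, then $H_z$ vanishes along the curve by (3.5). The element $\Theta_1=F-(\varphi-\varphi(0))r$ of $\mathcal A$ has lowest part $\bar F$. Choose a constant $\lambda$ such that the lowest part of $\Theta_2=r-\lambda\Theta_1$ is not a multiple of $\bar F$. Since $\mathcal L\Theta_2=0$, Lemma 4.4 shows that this lowest part is a non-zero multiple of $\zeta_1^m+\zeta_2^m$, with $m\ge1$ and $m\ne e+1$.

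The Jacobian of $(\Theta_1,\Theta_2)$ with respect to $(z,t)$ is $Pr_t-Mr_z=hH_z/2$. Its lowest part is therefore a non-zero multiple of
$$\frac{\zeta_1^e\zeta_2^{m-1}-\zeta_2^e\zeta_1^{m-1}}{\zeta_1-\zeta_2}.$$
This must vanish at $Z=Z_0$, so $\zeta_1/\zeta_2=\exp(\pm2i\theta)$ is a root of unity. That contradicts Cyr's theorem.

*Step 2: construction of $R$.* Let $d=e$ for odd $e$, and $d=e/2$ for even $e$. Let $R_t$ be obtained from $R_0$ by moving its zeros along the sections $z=0$, and put
$$R^\flat=(R_t/\Pi t)^{e/2d}.$$
This is a polynomial in $x$. By Proposition 4.3, at every zero it tends to $Z$ (for a suitable sign of $Z$) or to $Z^2$, according to the parity of $e$. Away from the zeros, $\xi/(R^\flat)^d$ tends to a constant $\gamma=\pm\Pi^{e/2}$. Comparing leading coefficients in Lemma 4.4, we see that $\xi\to\gamma C_e(Z)$ at every zero, with this same $\gamma$.

Fix a large $K$ and take $t$ small. Remove from the $x$-line the discs $|Z|\le K$ around the zeros. The function $\xi/\gamma(R^\flat)^d$ is holomorphic on the complement, including at $\infty$, and is close to 1 on its boundary. So it is close to 1 on the whole complement, where $|R^\flat|$ is large. Hence $G^{-1}\circ\xi$ has a single-valued branch there whose ratio to $R^\flat$ is close to 1.

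On each disc, $G^{-1}\circ\xi$ has a holomorphic branch close to $Z$, respectively $Z^2$. Away from the critical points of $G$, this is the implicit function theorem. Near them it follows from Step 1, since $\xi$ and $G$ have simple critical points with exactly the same critical value.

The branches agree near the boundaries of the discs. They glue to an entire function $R$ of polynomial growth, which proves (1) and (2).

The critical points of $\xi$ outside the discs tend to points of $X_0$ with $P\ne0$, so their critical values tend to $\infty$. Inside a disc, $R$ has at most one critical point, and none if $e$ is odd. It is simple and its critical value tends to $0$. This proves (3).

*Step 3: the polynomial $\Sigma$.* The zeros of $G'(R)$ are simple, and $\Sigma$ vanishes doubly at them by Lemma 3.3(2). So $\Sigma=G'(R)^2\,\Sigma^*$ for a polynomial $\Sigma^*$ in $x$ of degree $\le2\deg R$.

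Let $Z_j$ be a root of $C_e$. Along a zero of $\xi$ with $Z\to Z_j$, Lemmas 3.3(1) and 4.4 give
$$\Sigma=-\sigma/\rho,\qquad \rho=-\nu\,C_{e-1}(Z_j)/C_e'(Z_j)\ne0 .$$
By Proposition 4.3, $\rho$ depends only on $Z_j^2$, and not on the disc. So $\Sigma^*$ is constant on the fibre of $R$ over each root of $G$. These fibres are reduced.

If $d\ge2$, take two roots $a_1,a_2$ of $G$. After subtracting a linear function of $R$, the polynomial $\Sigma^*$ is divisible by $(R-a_1)(R-a_2)$. By its degree, it is a polynomial in $R$.

There remains the case $d=1$, $e=2$. Here $\Sigma$ is constant on the zeros of $\xi$, so Lemma 3.5(2) gives
$$\Sigma=q_0(t)+q_2(t)\xi^2+\xi\Sigma_1,\qquad\deg\Sigma_1\le\max(0,k-l).$$
We are done if $l\ge k$, so suppose $l<k$. By (3.5), at most $l-1$ of the $k-1$ critical points of $\xi$ in the $x$-line, counted with multiplicity, have non-constant critical value. The others lie in the discs, are simple, and have critical value $-\gamma$. By Lemma 3.3(2), $d\Sigma_1/dx$ vanishes at each of them. As there are at least $k-l$ of them, $\Sigma_1$ is constant in $x$. ∎

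## 6. Regular polygons

In this section we determine the special fibre, and deduce the results of §1.

**Theorem 6.1** (Special fibre). *Up to scaling $\omega$, the surface $(X_0,\omega)$ is given by $f=x^n-1$ in case (I), and by $f=x(x^{n-1}-1)$ in case (II).*

The proof occupies §6.1 and §6.2. We use the coordinate $x$ of Theorem 5.1 and write $\omega=u\,dx$. In these two subsections $\partial_t$ is taken at fixed $x$, or equivalently at fixed $\xi$.

### 6.1. Separation of variables

Put
$$q=\Sigma/\xi_x^2,\qquad\beta=(q\xi_{xx}+\chi\xi)/\xi_x,\qquad\mathcal N=q\partial_x^2-\beta\partial_x .$$
Let $\mathcal N^*=\partial_x^2\circ q+\partial_x\circ\beta$ be the formal adjoint. The equation $\mathcal DU=0$ becomes
$$u_{tt}=\mathcal N^*u.\tag{6.1}$$
The critical points of $\xi$ in the $x$-line are simple, are not roots of $f$, and have constant non-zero critical values. So $q$ is a polynomial of degree $\le2$ by Lemma 3.3(2). Then (6.1) shows that $\beta$ has no finite poles, so it is a polynomial of degree $\le1$.

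From now on we define $Z$ exactly, by $x=Z$ in case (I) and $x=Z^2$ in case (II). Let
$$\mathcal N_0=(Z^2-4)\partial_Z^2+3Z\partial_Z .$$

**Lemma 6.2.** *We have $\mathcal N=s(t)\,\mathcal N_0$, where $4t^2s(t)\to1$ as $t\to0$.*

*Proof.* By Lemma 4.4, the lowest part of $\Sigma/\xi_z^2$ is $(z^2-4\nu t)/4t^2$. So the second order part of $4t^2\mathcal N$ tends to that of $\mathcal N_0$. Moreover,
$$\mathcal N\xi=-\chi\xi,\qquad -4t^2\chi\to e(e+2),\qquad\mathcal N_0C_e=e(e+2)C_e.$$
Hence $4t^2\mathcal N\to\mathcal N_0$.

Define $r_0$ in the same way as $r$, with the class $\partial_t[\omega]$ in place of $\mathbf b$. Let $\Theta$ be $r_0$ or $z-tr_0$. It has constant periods, so by (6.1) the function $(\partial_t^2-\mathcal N^*)(u\Theta)$ is rational in $x$. It has no finite poles, as one sees at a root of $f$ by using the odd branch of $\Theta$. It is $O(1/x)$ at infinity, so it vanishes. Consequently
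$$(ur_0)_{tt}=\mathcal N^*(ur_0),\qquad 2(ur_0)_t=(\partial_t^2-\mathcal N^*)(uz)=O(x^{1-n}).$$

For polynomials $\Phi(x)$ of degree $\le4$, put $m(\Phi)=\operatorname{Res}_\infty\Phi\,ur_0\,dx$. Since $n\ge7$, the two equations show that $m$ is independent of $t$ and that
$$m(\mathcal N\Phi)=0\qquad(\deg\Phi\le4).\tag{6.2}$$
Also $m(1)\ne0$, by reciprocity.

Letting $t\to0$, we see that (6.2) holds for $\mathcal N_0$ as well. On polynomials in $x$ of degree $\le4$, the image of $\mathcal N_0$ has codimension 1. It is killed by the functional $\int_{-2}^2\Phi\sqrt{4-Z^2}\,dZ$, so $m$ is a non-zero multiple of this positive functional.

Subtract a multiple $s(t)\mathcal N_0$ from $\mathcal N$ so that the result $\tilde q\partial_x^2-\tilde\beta\partial_x$ has $\tilde\beta$ constant in $x$. Taking $\Phi=x$ in (6.2) gives $\tilde\beta=0$. Then $m(\tilde q\,\Phi'')=0$ whenever $\deg\Phi''\le2$, and positivity gives $\tilde q=0$. ∎

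### 6.2. Motion of the roots

Choose $\vartheta(t)$ with $\vartheta'^{\,2}=s$, so that $|\operatorname{Re}\vartheta|\to\infty$ as $t\to0$. Write $Z=2\cosh\theta$.

At a root $x_i(t)$ of $f$, the most singular term of (6.1) gives $x_i'^{\,2}=q(x_i)$. So either $x_i$ is constant, or it is given by $\theta=\vartheta+\text{const}$ and tends to $\infty$. In case (I) all roots tend to $\infty$, because on $X_0$ they differ from the zero of $P$. In case (II) the same holds for all roots but one. That root tends to $0$, so it is identically $0$.

Hence in both cases $\omega=u^*dZ$, where $(u^*)^{-2}$ is a polynomial in $Z$ with simple roots
$$Z_i=2\cosh(\vartheta+c_i),\qquad i=1,\dots,N.$$
Here the $c_i$ are constants, $N=n$ in case (I), and $N=2n-2$ in case (II). By Lemma 6.2, equation (6.1) becomes
$$u^*_{tt}=\vartheta'^{\,2}\,(u^*_{\theta\theta}-u^*).$$
Near $Z_i$, write $u^*=A_i(t)(\theta-\vartheta-c_i)^{-1/2}+\cdots$. The terms with exponent $-3/2$ show that $A_i^2\vartheta'$ is constant. So the ratios $A_i/A_j$ are constant.

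On the other hand, up to a non-zero constant and a factor independent of $i$,
$$A_i^{-2}=\prod_{j=1}^N\sinh\Bigl(\vartheta+\frac{c_i+c_j}2\Bigr).$$
These $N$ functions of $\vartheta$ are thus proportional, and have the same zeros. In other words, the set $\{\exp(c_i+c_j)\}_j$ does not depend on $i$. The $N$ distinct numbers $\exp(c_j)$ therefore form a coset of the group of $N$th roots of unity.

Letting $t\to0$, the ratios $Z_j/Z_1$ tend to the $N$th roots of unity. Return to the original coordinate, and place the zero of $P$ on $X_0$ at the origin. In case (I), the roots of $f(x,0)$ are the vertices of a regular $n$-gon centred at $0$. In case (II), they are the vertices of a regular $(n-1)$-gon together with its centre. This proves Theorem 6.1. ∎

### 6.3. Proofs of the main results

Suppose $(X,\omega)$ is a non-arithmetic Veech surface in a hyperelliptic component. By [M2, §2], it covers a primitive Veech surface $(X_1,\omega_1)$ of genus $\ge2$ with the same trace field.

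Ratios of holomorphic differentials on $X_1$ pull back to $\mathbb C(x)$. So $X_1$ is hyperelliptic, and the cover commutes with the involutions. The zeros of $\omega_1$ are images of zeros of $\omega$, so they form a single orbit of the involution. Thus $(X_1,\omega_1)$ again lies in a hyperelliptic component. Writing it as $(y_1^2=f_1(x_1),\,dx_1/y_1)$, the cover is given by a polynomial $x_1(x)$ with
$$f\cdot(dx_1/dx)^2=f_1(x_1).\tag{6.3}$$

*Proof of Theorem 1.1.* By Theorem 6.1, the orbit of a primitive Veech surface of genus $g\ge3$ contains a surface with $f=x^n-1$ or $f=x(x^{n-1}-1)$. For even $n$, the first is not primitive: take $x_1=x^2$. This leaves the three surfaces in the table.

They are non-arithmetic Veech surfaces by [V1, V2], and it remains to check that they are primitive. Let $x_1$ define the primitive quotient, and let $a=\deg x_1$ and $n_1=\deg f_1$. By (6.3), $a(n_1-2)=n-2$, so $a<n-1$. At infinity, $z^{-2/(n_1-2)}$ equals both a linear function of $x_1$ plus $o(1)$, and a multiple of $x^a(1+O(x^{1-n}))$. So we may take $x_1=x^a$.

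Now (6.3) says that $x^{2a-2}f$ is a polynomial in $x^a$. For each entry of the table this forces $a=1$. The last assertion of the theorem follows by passing to the primitive quotient. ∎

*Proof of Theorem 1.2.* The regular or double regular $N$-gon in the table has trace field $\mathbb Q(\cos(2\pi/N))$. This is quadratic only for $N=5,8,10,12$, and the first three values have genus 2. Now apply Theorem 1.1. ∎

*Proof of Corollary 1.3.* By [A2, Theorem 1.1], every orbit in a hyperelliptic component of genus $g\ge3$ is closed, dense, or contained in a locus of branched covers. The last possibility is excluded by primitivity. A surface with closed orbit is a Veech surface by a theorem of Smillie (see [SW]), so Theorem 1.1 applies. ∎

## References

[A1] P. Apisa, *GL₂ℝ orbit closures in hyperelliptic components of strata*, Duke Math. J. 167 (2018), 679–742.

[A2] P. Apisa, *Rank one orbit closures in $\mathcal H^{hyp}(g-1,g-1)$*, Geom. Funct. Anal. 29 (2019); arXiv:1710.05507.

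[BHM] M. Bainbridge, P. Habegger, M. Möller, *Teichmüller curves in genus three and just likely intersections in $\mathbb G_m^n\times\mathbb G_a^n$*, Publ. Math. IHÉS 124 (2016), 1–98.

[C] V. Cyr, *A number theoretic question arising in the geometry of plane curves and in billiard dynamics*, Proc. Amer. Math. Soc. 140 (2012); arXiv:1103.5072.

[EFW] A. Eskin, S. Filip, A. Wright, *The algebraic hull of the Kontsevich–Zorich cocycle*, Ann. of Math. 188 (2018), 281–313.

[GJ] E. Gutkin, C. Judge, *Affine mappings of translation surfaces: geometry and arithmetic*, Duke Math. J. 103 (2000), 191–213.

[L1] M. Lee, *Complete classification of algebraically primitive Teichmüller curves in $\Omega\mathcal M_g(g-1,g-1)^{\rm hyp}$*, arXiv:2609.24587.

[L2] M. Lee, *Algebraically primitive Teichmüller curves in $\Omega\mathcal M_g(2g-2)^{\rm hyp}$*, arXiv:2609.26903.

[Ma] Yu. I. Manin, *Rational points on algebraic curves over function fields*, Izv. Akad. Nauk SSSR Ser. Mat. 27 (1963), 1395–1440.

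[Mc] C. T. McMullen, *Billiards and Teichmüller curves*, Bull. Amer. Math. Soc. 60 (2023), 195–250.

[M1] M. Möller, *Variations of Hodge structures of a Teichmüller curve*, J. Amer. Math. Soc. 19 (2006), 327–344.

[M2] M. Möller, *Periodic points on Veech surfaces and the Mordell–Weil group over a Teichmüller curve*, Invent. Math. 165 (2006), 633–649.

[M3] M. Möller, *Finiteness results for Teichmüller curves*, Ann. Inst. Fourier 58 (2008), 63–83.

[SW] J. Smillie, B. Weiss, *Minimal sets for flows on moduli space*, Israel J. Math. 142 (2004), 249–260.

[V1] W. A. Veech, *Teichmüller curves in moduli space, Eisenstein series and an application to triangular billiards*, Invent. Math. 97 (1989), 553–583.

[V2] W. A. Veech, *The billiard in a regular polygon*, Geom. Funct. Anal. 2 (1992), 341–379.

[W] K. Winsor, *Uniqueness of the Veech 14-gon*, arXiv:2210.09702.

[YZ] F. Yu, K. Zuo, *Weierstrass filtration on Teichmüller curves and Lyapunov exponents*, J. Mod. Dyn. 7 (2013), 209–237.
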